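\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{\bf Definition}
\newtheorem{remark}{\sc Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Scale-critical flows in planar exterior domains]{Stability and instability of small scale-critical flows in planar exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

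\begin{abstract}
We show that a stationary Navier--Stokes flow outside a planar obstacle can be unstable however small $\sup|x||U(x)|$ is. For small flows asymptotic to the vortex-source $(\gamma x+\alpha x^\perp)/|x|^2$, and for an arbitrary smooth obstacle, we find the asymptotically sharp criterion. The flow is unstable if $\gamma/\alpha^2$ lies inside a certain interval centered at $1/4$, and is asymptotically stable in $L^2$ if $\gamma/\alpha^2$ stays away from this interval. In particular, small flows of this type without flux, or with suction, are stable around every such obstacle. The missing Hardy inequality is replaced by a factorized Neumann series that comes from the theory of Morrey drifts.
\end{abstract}

\keywords{Navier--Stokes equations, exterior domains, scale-critical decay, stability, singular drifts}
\subjclass[2020]{35Q30, 35B35 (primary), 76D05, 35P15 (secondary)}

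\maketitle

\section{Introduction}

\textbf{1.~}Let $\OO\ni0$ be the interior of a smooth Jordan curve in $\R^2$, and let $\Omega:=\R^2\setminus\overline\OO$. Let $U$ be a stationary solution of the Navier--Stokes equations in $\Omega$ with unit viscosity, driven by a boundary velocity or by a force. A disturbance $v$ of $U$ evolves according to
\begin{equation}\label{ns}
\begin{gathered}
\partial_tv-\Delta v+\dv(U\odot v+v\otimes v)+\nabla p=0,\quad \dv v=0\quad\text{in }\Omega,\\
v|_{\partial\Omega}=0,\qquad v(0)=v_0,
\end{gathered}
\end{equation}
where $U\odot v:=U\otimes v+v\otimes U$. The scale-invariant size of $U$ is $\sup|x||U(x)|$. We study the following question: \emph{is $U$ stable whenever this quantity is small?}

In dimensions $d\geq3$ the answer is yes, see Heywood \cite{He} and Borchers--Miyakawa \cite{BM}. In the plane Hardy's inequality holds only with a logarithmic loss, and the standard energy argument needs $|U|\leq\eps/(|x|\log|x|)$ at infinity. This excludes the most basic exact solutions, the vortex-sources
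\begin{equation}\label{vs}
U_{\alpha,\gamma}(x):=\frac{\gamma x+\alpha x^\perp}{|x|^2},\qquad x^\perp:=(-x_2,x_1),
\end{equation}
which have circulation $2\pi\alpha$ and flux $2\pi\gamma$.

Several cases of critical decay are understood. Hardy's inequality is restored if the domain, the flow and the disturbances are suitably symmetric, see Yamazaki \cite{Ya} and Guillod \cite{Gu}. In \cite{Gu} it was also proved that $U_{0,\gamma}$ with $|\gamma|<1$, plus a small term of faster decay, is stable under all $L^2$ disturbances. Flows with rotation are harder. Maekawa \cite{M} proved that $U_{\alpha,0}$ with small $\alpha$ is stable under small $L^2$ disturbances when $\OO$ is a disc. Higaki extended this to obstacles close to a disc \cite{H1}, and to $U_{\alpha,\gamma}$ with small suction $\gamma<0$ outside a disc \cite{H2}. These three papers rely on separation of variables and Bessel functions. As far as we know, the stability of rotating flows has remained open for general obstacles, and also for the disc in the case of injection $\gamma>0$.

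We settle both problems, and the second one shows that the answer to the question above is no. Here is a short version of Theorem \ref{thm1}.

\begin{theorem*}
There is a number $\Theta=\Theta(\OO)\in[\frac14,\frac25)$, equal to $\frac14$ for a disc, with the following property. Let $U$ be the sum of $U_{\alpha,\gamma}$ and a term that decays faster by a power of $|x|$. Let $\eta>0$, and let both terms be sufficiently small.

{\rm(\textit{i})} If $|4\gamma-\alpha^2|\geq(\Theta+\eta)\alpha^2$, then $U$ is asymptotically stable under small $L^2$ disturbances.

{\rm(\textit{ii})} If $\alpha\neq0$ and $|4\gamma-\alpha^2|\leq(\Theta-\eta)\alpha^2$, then $U$ is linearly and nonlinearly unstable.
\end{theorem*}

Let us list some examples.

\smallskip

1) The field $U_{\alpha,\gamma}$, with pressure $-\frac12|U_{\alpha,\gamma}|^2$, solves the unforced equations in every $\Omega$. Taking $\gamma=\alpha^2/4$ and $\alpha\to0$, we obtain arbitrarily small unstable flows around every obstacle.

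\smallskip

2) If $\OO$ is the unit disc, $U_{\alpha,\gamma}$ is the flow around a porous cylinder that rotates with speed $\alpha$ and injects fluid with speed $\gamma$. As $\alpha\to0$, the range of instability is $\frac3{16}<\gamma/\alpha^2<\frac5{16}$. Both weaker and stronger (but still small) injection give stable flows.

\smallskip

3) Let $G=\log|x|+O(1)$ be the Green function of $\Omega$ with pole at infinity. Then $\alpha\nabla^\perp G$ is an unforced flow tangent to the wall. It is stable for small $\alpha$, whatever the shape of $\OO$. More generally, every small flow covered by the theorem is stable if $\gamma\leq\alpha^2/8$ or $\gamma\geq3\alpha^2/8$.

\smallskip

Theorem \ref{thm2} below deals with other profiles that are homogeneous of degree $-1$.

\medskip

\textbf{2.~}The energy method estimates $\int U\odot v:\nabla v$ by $\|\,|U|v\|_2\|\nabla v\|_2$, and so requires $|U|^2$ to be form-bounded. In the plane $|x|^{-2}$ is not form-bounded, and $|x|^{-1}$ belongs to the scale-invariant Morrey class only with integrability exponents $q<2$. For scalar parabolic equations, Kinzebulatov \cite{K} showed how to treat drifts $b$ in exactly this range of $q$. One splits $|b|$ into two fractional powers, attaches them to the two sides of the free resolvent, and sums the resulting Neumann series. The price is a shift of the scale of Sobolev spaces away from the energy space. See \cite{KY,JKY} for later applications to stable and kinetic SDEs.

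This idea is the basis of our proofs. It gives the resolvent of the linearized Navier--Stokes operator on the whole plane, as a map $H^{-1-\beta}\to H^{1-\beta}$, uniformly as the spectral parameter tends to zero (Proposition \ref{prop1}). The source in \cite{K} is split in $L^p$ with exponents $1/p$ and $1/p'$. We use exponents $\beta$ and $1-\beta$ in $L^2$, where the required weighted bounds are classical. A second series of the same kind converges on the other side of the energy space. Comparing the two series, in the spirit of Kondrat'ev \cite{Ko}, we reduce the exterior problem to a $2\times2$ linear system for the force exerted by the obstacle (Proposition \ref{prop3}). No separation of variables in the resolvent problem is needed.

\medskip

\textbf{3.~}The mechanism of the instability can be described informally. Between the obstacle and the diffusion length $|\lambda|^{-1/2}$, a mode $e^{\lambda t}v$ is almost stationary, and on each dyadic annulus it is almost a uniform stream. The background rotation turns this stream by an angle of about $\alpha/2$ per unit of $\log|x|$. After a full turn, the contributions of the different scales to the mobility of the obstacle cancel, provided that they have almost equal size. Rotation changes their size at the rate $-\alpha^2/8$, and flux changes it at the rate $\gamma/2$. So the cancellation occurs for $\gamma\approx\alpha^2/4$ and $|\lambda|\approx e^{-8\pi/|\alpha|}$. For the disc, the exponent responsible for these rates already plays a central role in \cite{M,H2}.

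\subsection*{Notations}
We fix $\beta\in(0,\frac14]$ and $R$ with $\overline\OO\subset B_{R/2}$, where $B_r:=\{|x|<r\}$. Constants $C$, including those in $O(\cdot)$, depend only on $\Omega$ and $\beta$ unless stated otherwise. The pairing $\langle\cdot,\cdot\rangle$ is bilinear. Functions on $\Omega$ are extended by zero. We write $I$ for the identity matrix and $J$ for the rotation by $\pi/2$.

The spectral parameter is $\lambda=z^2$, where $z\in\Sigma:=\{z\neq0:|\arg z|\leq3\pi/8\}$. Thus $|\lambda+|\xi|^2|\geq C^{-1}(|z|+|\xi|)^2$. For functions on $\R^2$, with $\hat u(\xi)=\int e^{-ix\cdot\xi}u\,dx$, put
$$
\|u\|_{\dot H^s}:=\||\xi|^s\hat u\|_2,\qquad \|u\|_{s,z}:=\|(|z|+|\xi|)^s\hat u\|_2,\qquad \|u\|_{X_s}:=\||x|^{-s}u\|_2.
$$
We use the fractional Hardy inequalities \cite{SW,Hb}: for $0<\theta<1$,
\begin{equation}\label{hardy}
\|u\|_{X_\theta}\leq C_\theta\|u\|_{\dot H^\theta},\qquad \|u\|_{\dot H^{-\theta}}\leq C_\theta\|u\|_{X_{-\theta}}.
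\end{equation}
A function $h$ with $\nabla h\in\dot H^\beta$ is continuous. By \eqref{hardy} and the one-dimensional Hardy inequality on rays,
\begin{equation}\label{hardy2}
\|h\|_{X_{1+\beta}}+\|\nabla h\|_{X_\beta}\leq C\|h\|_{\dot H^{1+\beta}}\quad\text{if }h(0)=0.
\end{equation}

Let $\PP$ be the Leray projection on $\R^2$, with symbol $I-\xi\otimes\xi/|\xi|^2$. Put $\cS:=(-\Delta)^{-1}\PP:\dot H^{-1-\beta}\to\dot H^{1-\beta}$. The Stokeslet is
$$
E(x):=\frac1{4\pi}\Big((c_*-\log|x|)I+\frac{x\otimes x}{|x|^2}\Big),
$$
where the real constant $c_*$ is fixed in \eqref{Eexp}. Let $\mathcal D$ be the space of vector fields $\mu\in H^{-1}(\R^2)$ supported in $\overline\OO$, and let $\mu(1)\in\C^2$ be the total mass of $\mu$.

Let $\mathcal H$ and $V$ be the closures, in $L^2$ and in $H^1$, of the solenoidal fields in $C_c^\infty(\Omega)$. The linearized operator $L:V\to V'$ is given by
$$
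\langle Lv,\varphi\rangle:=\int_\Omega(\nabla v-U\odot v):\nabla\varphi\,dx.
$$
Elements of $H^{-1}(\R^2)$ are regarded as elements of $V'$ by restriction.

\section{Main results}

\textbf{1.~}We assume that $U$ is real and solenoidal, that $U$ and $\nabla U$ are bounded on $\Omega$, and that
\begin{equation}\label{H}
|U_\infty(x)|\leq\frac\eps{|x|}\quad\text{on }\R^2\setminus\{0\},\qquad |U(x)-U_\infty(x)|\leq\frac{\eps}{|x|^{1+2\beta}}\quad\text{on }\Omega,
\end{equation}
where the \emph{profile} $U_\infty$ is continuous and homogeneous of degree $-1$. The equation satisfied by $U$ will not be used.

The terms with $U$ in \eqref{ns} are of lower order and have bounded coefficients, so the classical two-dimensional theory applies (see e.g.\,\cite{So}). For real $v_0\in\mathcal H$ there is a unique solution $v\in C([0,\infty);\mathcal H)\cap L^2_\loc([0,\infty);V)$. It depends continuously on $v_0$, and it belongs to $C([0,\infty);V)$ if $v_0\in V$.

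\begin{definition*}
We call $U$ \emph{asymptotically stable} if there are $\varsigma,C_0>0$ such that $\|v_0\|_2\leq\varsigma$ implies
$$
\|v(t)\|_2+t^{1/4}\|v(t)\|_4\leq C_0\|v_0\|_2\quad(t>0),
$$
and the left-hand side tends to $0$ as $t\to\infty$.

We call $U$ \emph{unstable} if $-L$ has an eigenvalue with positive real part, and there is $\varsigma>0$ such that $\sup_t\|v(t)\|_2\geq\varsigma$ for some initial data of arbitrarily small $H^1$ norm.
\end{definition*}

The shape of the obstacle enters through its Stokes capacity matrix.

\begin{lemma}\label{lem1}
There is a unique real symmetric matrix $\Lambda$ with the following property: for every $F\in\R^2$ there is a real $\mu_F\in\mathcal D$ such that
$$
\mu_F(1)=F,\qquad 4\pi E*\mu_F=\Lambda F\quad\text{on }\OO.
$$
If $\Lambda_0\pm\kappa$, $\kappa\geq0$, are its eigenvalues, then $\kappa\leq\frac14+\log2$. For a disc, $\kappa=0$.
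\end{lemma}

We choose $\mu_F$ linear in $F$ and extend it to $F\in\C^2$. The number $\kappa$ does not depend on $c_*$. Put
$$
\Theta:=\sqrt{\frac1{16}+\frac{\kappa^2}{\pi^2}},\qquad\text{so that}\quad\frac14\leq\Theta<\frac25.
$$

\begin{theorem}[Vortex-source profile]\label{thm1}
For every $\eta\in(0,\frac14]$ there is $\eps_0=\eps_0(\Omega,\beta,\eta)>0$ such that the following holds whenever \eqref{H} is satisfied with $U_\infty=U_{\alpha,\gamma}$ and $\eps\leq\eps_0$.

\smallskip

{\rm(\textit{i})} If $|4\gamma-\alpha^2|\geq(\Theta+\eta)\alpha^2$, then $U$ is asymptotically stable. The constants $\varsigma$, $C_0$ depend only on $\Omega$, $\beta$, $\eta$.

\smallskip

{\rm(\textit{ii})} If $\alpha\neq0$ and $|4\gamma-\alpha^2|\leq(\Theta-\eta)\alpha^2$, then $U$ is unstable. Moreover, $-L$ has an eigenvalue $\lambda$ with
$$
\re\lambda>0,\qquad C^{-1}e^{-8\pi/|\alpha|}\leq|\lambda|\leq Ce^{-8\pi/|\alpha|}.
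$$
\end{theorem}

\medskip

\textbf{2.~}For a general profile we define the flux coefficient by
$$
\gamma:=\frac1{2\pi}\int_{|x|=1}U_\infty\cdot x\,ds.
$$
An orthogonal matrix $O$ is a \emph{symmetry} of $U_\infty$ if $U_\infty(Ox)=OU_\infty(x)$ for all $x\neq0$.

\begin{theorem}[General profile]\label{thm2}
There are $\eps_0,A>0$, depending only on $\Omega$ and $\beta$, such that the following holds. Let \eqref{H} be satisfied with $\eps\leq\eps_0$. If $|\gamma|\geq A\eps^2$, or if some reflection is a symmetry of $U_\infty$, then $U$ is asymptotically stable.
\end{theorem}

No symmetry is required of $\Omega$, of $U-U_\infty$, or of the disturbances.

\subsection{Key bounds}
In this subsection $\eps\leq\eps_0(\Omega,\beta)$. We start with the whole plane. Following \cite{K}, we split the critical weight as $|x|^{-1}=|x|^{-\beta}|x|^{-(1-\beta)}$ and put
$$
\mathcal Ru:=|x|^{\beta}\,U_\infty\odot u,\qquad \mathcal Q\phi:=(\lambda-\Delta)^{-1}\PP\dv(|x|^{-\beta}\phi),\qquad \mathcal T:=\mathcal R\mathcal Q.
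$$

\begin{proposition}\label{prop1}
For $z\in\Sigma$ we have $\|\mathcal T\|_{L^2\to L^2}\leq C\eps$. For every $g\in H^{-1-\beta}(\R^2)$ the equation
\begin{equation}\label{plane}
(\lambda-\Delta)u+\PP\dv(U_\infty\odot u)=\PP g
\end{equation}
has a unique solution in $H^{1-\beta}(\R^2)$, namely
$$
u=u_g-\mathcal Q(1+\mathcal T)^{-1}\mathcal Ru_g,\qquad u_g:=(\lambda-\Delta)^{-1}\PP g.
$$
It satisfies $\|u\|_{1-\beta,z}\leq C\|g\|_{-1-\beta,z}$.
\end{proposition}

\begin{proof}
By \eqref{hardy},
$$
\|\mathcal Ru\|_2\leq C\eps\|u\|_{1-\beta,z},\qquad
\|\mathcal Q\phi\|_{1-\beta,z}\leq C\||x|^{-\beta}\phi\|_{\dot H^{-\beta}}\leq C\|\phi\|_2.
$$
Also, $\|u_g\|_{1-\beta,z}\leq C\|g\|_{-1-\beta,z}$. Equation \eqref{plane} reads $u=u_g-\mathcal Q\mathcal Ru$, and the Neumann series converges.
\end{proof}

The next two propositions describe the effect of the obstacle in terms of two real $2\times2$ matrices $Z$ and $B$. They depend only on $U_\infty$ and are defined by \eqref{dil} below. Put
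$$
\Gamma_S:=\int_0^Se^{sZ}ds.
$$

\begin{proposition}\label{prop2}
{\rm(\textit{i})} $\|Z\|+\|B-I\|\leq C\eps$ and $\tr Z=\gamma+O(\eps^2)$.

{\rm(\textit{ii})} $Z$ commutes with every symmetry of $U_\infty$.

{\rm(\textit{iii})} If $U_\infty=U_{\alpha,\gamma}$, then the eigenvalues of $Z$ are $\zeta$ and $\bar\zeta$, where $\zeta$ is the root close to $0$ of
\begin{equation}\label{zeta}
\zeta^2-(2+\gamma)\zeta+\gamma-i\alpha=0.
\end{equation}
\end{proposition}

Consider the resolvent problem
\begin{equation}\label{res}
(\lambda+L)v=f,\qquad v\in V,\quad f\in H^{-1+\beta}(\R^2).
\end{equation}
We associate with $f$ the quantities
$$
N:=|z|^{-\beta}\|f\|_{-1+\beta,z},\qquad a:=u_f(0).
$$
By the Cauchy--Schwarz inequality, $|a|\leq CN$. The \emph{force} $F\in\C^2$ exerted by the obstacle is defined by
\begin{equation}\label{force}
F\cdot e:=\langle\lambda v-\Delta v+\dv(U\odot v)-f,\varphi_e\rangle,\qquad e\in\R^2.
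\end{equation}
Here $\varphi_e\in C_c^\infty(\R^2)$ is a fixed solenoidal field that equals $e$ near $\overline\OO$.

\begin{proposition}\label{prop3}
Let $z=e^{-S+i\phi}\in\Sigma$, $|z|\leq\sqrt\eps$, and let $v$ solve \eqref{res}. Then
\begin{equation}\label{apriori}
|z|^\beta\|v\|_{1-\beta,z}\leq C(|F|+N),
\end{equation}
and
\begin{equation}\label{match}
\big(\Gamma_S+e^{SZ}\Lambda-i\phi I\big)BF=-4\pi a+e^{SZ}r_1+r_2,
\end{equation}
where $|r_1|+|r_2|\leq C\eps^{\beta/2}(|F|+N)$.
\end{proposition}

Finally, the nonlinear problem is governed by the linear one.

\begin{proposition}\label{prop4}
{\rm(\textit{i})} Let $\eta\in(0,\pi/8]$. Suppose that all solutions of \eqref{res} with $|\arg z|\leq\frac\pi4+\eta$ and $|z|\leq\sqrt\eps$ satisfy $|F|\leq C_1N$. Then $U$ is asymptotically stable, with constants that depend only on $\Omega$, $\beta$, $\eta$, $C_1$.

{\rm(\textit{ii})} If $-L$ has an eigenvalue with positive real part, then $U$ is unstable.
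\end{proposition}

\subsection{Some remarks}

\begin{remark}
The instability is caused by the obstacle. Proposition \ref{prop1} does not use the homogeneity of $U_\infty$. On $\Omega=\R^2$ it therefore gives estimate \eqref{resest} below, and hence stability, for every solenoidal $U\in W^{1,\infty}$ with $\sup|x||U|$ small.
\end{remark}

\begin{remark}
We do not decide what happens when $|4\gamma/\alpha^2-1|\to\Theta$ as $\eps\to0$. Nor do we classify all profiles with flux $O(\eps^2)$ and no mirror symmetry, although Proposition \ref{prop3} applies to them. Our stability statements concern small disturbances, so they do not contain the results of \cite{Gu} on large ones.
\end{remark}

\section{Proof of Lemma \ref{lem1} and an estimate at the obstacle}

We will use three standard facts.

(a) If $\mu\in\mathcal D$, and $\varphi\in H^1_\loc$ vanishes on $\OO$, then $\langle\mu,\varphi\rangle=0$. This holds since $\partial\Omega$ is smooth.

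(b) A solenoidal $\varphi\in H^1(B_R)$ coincides near $\overline\OO$ with a compactly supported solenoidal field whose $H^1$ norm is at most $C\|\varphi\|_{H^1(B_R)}$. To see this, cut off the stream function.

(c) Let $\Xi\in H^{-1}(\R^2)$ annihilate the solenoidal fields in $C_c^\infty(\Omega)$. By de Rham's theorem (see \cite[Ch.\,III]{Ga}), $\Xi=-\nabla p$ in $\Omega$, where $p$ is square integrable on bounded subsets of $\Omega$. Extending $p$ by zero, we get $\mu:=\Xi+\nabla p\in\mathcal D$, and $\PP\mu=\PP\Xi$.

If $\mu_0\in\mathcal D$ and $\mu_0(1)=0$, then $w:=E*\mu_0=\cS\mu_0$. By Plancherel's theorem,
\begin{equation}\label{energy}
\langle\mu_0,\bar w\rangle=\|\nabla w\|_2^2,\qquad\langle\mu_0,\varphi\rangle=\int\nabla w:\nabla\varphi\,dx
\end{equation}
for solenoidal $\varph\in H^1(\R^2)$ with compact support.

\begin{proof}[Proof of Lemma \ref{lem1}]
The existence of $\mu_F$ is classical, cf.\,\cite{HK}. We include a short argument. Take $\varrho\in C_c^\infty(\OO)$ of mass one. Let $w$ minimize $\|\nabla w\|_2$ among the solenoidal fields in $H^1_\loc(\R^2)$ that equal $-E*(\varrho F)$ on $\OO$. This class is not empty by (b). By (c), $-\Delta w+\nabla p=\mu_0\in\mathcal D$. Since $\varphi_e-e$ is an admissible variation, $\mu_0(1)=0$. The field $w-E*\mu_0$ has a harmonic gradient in $L^2$, so it is constant. Therefore $\mu_F:=\varrho F+\mu_0$ has mass $F$, and its potential is constant on $\OO$.

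The form $\mathcal E(\mu,\mu'):=4\pi\langle\mu,E*\mu'\rangle$ is symmetric. By (a), $\mathcal E(\mu,\mu_F)=\mu(1)\cdot\Lambda F$. Hence $\Lambda$ is symmetric. By \eqref{energy},
\begin{equation}\label{min}
F\cdot\Lambda F=\min\{\mathcal E(\mu,\mu):\mu\in\mathcal D\text{ real},\ \mu(1)=F\},
\end{equation}
which also shows that $\Lambda$ is unique.

Let $\varrho_r$ be the uniform probability measure on a circle of radius $r$. Inside the circle, $4\pi E*\varrho_r=(c_*+\frac12-\log r)I$. Indeed, in complex notation, the traceless part of $(y-x)\otimes(y-x)/|y-x|^2$ is given by $(y-x)/(\bar y-\bar x)$. For $|x|<1=|y|$ this equals $y(y-x)/(1-\bar xy)$, which has mean zero in $y$. So $\kappa=0$ for a disc.

In general, $\OO$ lies in a disc of radius $D:={\rm diam}\,\OO$, and \eqref{min} gives $\Lambda\geq(c_*+\frac12-\log D)I$. Now test \eqref{min} with $F$ times the logarithmic equilibrium measure of $\overline\OO$. This gives $\Lambda\leq(c_*+1-\log{\rm cap}\,\overline\OO)I$. Since $\overline\OO$ is connected, ${\rm cap}\,\overline\OO\geq D/4$, see \cite[Sect.\,5.3]{Ra}. Thus $2\kappa\leq\frac12+\log4$.
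\end{proof}

\begin{lemma}\label{lem2}
Let $\mu\in\mathcal D$, $F=\mu(1)$, $c\in\C^2$, and let $b\in H^1(B_R)$ be solenoidal. If $E*\mu+c+b=0$ on $\OO$, then
$$
\|E*(\mu-\mu_F)\|_{\dot H^{1-\beta}}+|4\pi c+\Lambda F|\leq C\|b\|_{H^1(B_R)}.
$$
\end{lemma}

\begin{proof}
Put $\mu_0:=\mu-\mu_F$ and $w:=E*\mu_0$. By (b) and \eqref{energy},
\begin{equation}\label{dual}
|\langle\mu_0,\varphi\rangle|\leq C\|\nabla w\|_2\|\varphi\|_{H^1(B_R)}\quad\text{for solenoidal }\varphi\in H^1(B_R).
\end{equation}
On $\OO$ we have $w+b=-c-\frac1{4\pi}\Lambda F$, which is a constant. By (a), $\|\nabla w\|_2^2=-\langle\mu_0,\bar b\rangle$. So \eqref{dual} gives $\|\nabla w\|_2\leq C\|b\|_{H^1(B_R)}$.

For $|\xi|\leq1$ apply \eqref{dual} to $\varphi=(e^{-ix\cdot\xi}-1)\xi^\perp/|\xi|$. We get $|\xi|^2|\hat w(\xi)|\leq C|\xi|\|\nabla w\|_2$, and therefore $\|w\|_{\dot H^{1-\beta}}\leq C\|\nabla w\|_2$. It remains to average $w+b$ over $\OO$ and use \eqref{hardy}.
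\end{proof}

\section{Proof of Proposition \ref{prop2}}

\textit{Step 1: the operators at $\lambda=0$.} Define a matrix kernel $k$ by
$$
(k(x,y)e)_i:=-\sum_{j,l}(\partial_jE_{il})(x-y)\,(U_\infty(y)\odot e)_{jl}.
$$
It is homogeneous of degree $-2$ in $(x,y)$, and
$$
|k(x,y)|\leq\frac{C\eps}{|x-y||y|},\qquad|k(x,y)-k(0,y)|\leq\frac{C\eps|x|}{|x-y||y|^2}.
$$
Let $K^-$ and $K^+$ be the integral operators with kernels $k(x,y)$ and $k(x,y)-k(0,y)$, respectively. Thus $K^-u=-\cS\dv(U_\infty\odot u)$.

The kernel of $(-\Delta)^{-1/2}$ is a multiple of $|x-y|^{-1}$. Hence, by \eqref{hardy}, the operator with kernel $|x-y|^{-1}|y|^{-1}$ is bounded on $X_\theta$ for $0<\theta<1$. Apply this to $|u|$ with $\theta=1-\beta$, and to $|u|/|x|$ with $\theta=\beta$. We obtain
$$
\|K^-\|_{X_{1-\beta}\to X_{1-\beta}}+\|K^+\|_{X_{1+\beta}\to X_{1+\beta}}\leq C\eps.
$$

Let $Y$ be the space with norm $\|u\|_Y:=\|\min(|x|^{-1+\beta},|x|^{-1-\beta})u\|_2$. It contains $X_{1\pm\beta}$, the constants and $E$, but no nonconstant polynomial. Put
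$$
Ku:=K^-(\mathbf 1_{B_1}u)+K^+(\mathbf 1_{\R^2\setminus B_1}u),\qquad\text{so that}\quad\|K\|_{Y\to Y}\leq C\eps.
$$
We have
\begin{equation}\label{ell}
\begin{aligned}
Ku&=K^-u-\ell^-(u)\ \text{ on }X_{1-\beta},&\ell^-(u)&:=\int_{|y|>1}k(0,y)u\,dy,\\
Ku&=K^+u+\ell^+(u)\ \text{ on }X_{1+\beta},&\ell^+(u)&:=\int_{|y|<1}k(0,y)u\,dy,
\end{aligned}
\end{equation}
and $|\ell^\pm(u)|\leq C\eps\|u\|_{X_{1\pm\beta}}$ by the Cauchy--Schwarz inequality.

\medskip

\textit{Step 2: definition of $Z$ and $B$.} For $F,c\in\C^2$ put
$$
\Phi(F,c):=(1-K)^{-1}(EF+c)\in Y.
$$
The map $\Phi$ is injective. Let $D_su:=u(e^s\cdot)$. The operators $K^\pm$ commute with $D_s$. For $s\geq0$, a change of variables gives
$$
D_sKu=KD_su+m_s(u),\qquad m_s(u):=-\int_{1<|y|<e^s}k(0,y)u(y)\,dy.
$$
Also, $D_sE=E-\frac s{4\pi}I$. Therefore $D_s\Phi(F,c)=\Phi(F,c_s)$, where
\begin{equation}\label{cs}
c_s=c-\frac s{4\pi}F+m_s(\Phi(F,c)).
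\end{equation}
The maps $(F,c)\mapsto(F,c_s)$ form a continuous semigroup of real linear maps. So there are real matrices $Z$, $B$ such that
\begin{equation}\label{dil}
D_s\Phi(F,c)=\Phi\Big(F,\ e^{sZ}c-\frac1{4\pi}\Gamma_sBF\Big),\qquad s\geq0.
\end{equation}

\medskip

\textit{Step 3: proof of {\rm(\textit{i})} and {\rm(\textit{ii})}.} For $s\in[0,1]$ we have $|m_s(u)|\leq C\eps\|u\|_Y$. By \eqref{cs} with $F=0$, $\|e^{sZ}-I\|\leq C\eps$ on $[0,1]$. Hence $Z$ is the principal logarithm of $e^Z$, and $\|Z\|\leq C\eps$. Since $\|\Phi(0,c)-c\|_Y\leq C\eps|c|$,
$$
Z=-\int_{1<|y|<e}k(0,y)\,dy+O(\eps^2).
$$
The gradient of $E$ is odd and $\dv E=0$. So
$$
\tr k(0,y)=U_\infty\cdot\nabla\tr E(y)=-\frac{U_\infty(y)\cdot y}{2\pi|y|^2},
$$
and $\tr Z=\gamma+O(\eps^2)$. By \eqref{cs} with $c=0$, $\Gamma_1B=I+O(\eps)$. Hence $B=I+O(\eps)$.

If $O$ is a symmetry of $U_\infty$, then the map $u\mapsto Ou(O^{-1}\cdot)$ commutes with $K$ and with $D_s$. It sends $\Phi(0,c)$ to $\Phi(0,Oc)$. This proves (\textit{ii}).

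\medskip

\textit{Step 4: proof of {\rm(\textit{iii})}.} If $\alpha=\gamma=0$, then $Z=0$ and $\zeta=0$. Otherwise $0<|\zeta|\leq C\eps<\beta$. In polar coordinates, put $u:=\nabla^\perp(r^{1+\zeta}e^{i\theta})\in Y$. Its vorticity $\omega$ is a multiple of $r^{\zeta-1}e^{i\theta}$. Away from the origin, $U_{\alpha,\gamma}$ is solenoidal and irrotational, so
\begin{align*}
\curl\big(-\Delta u+\dv(U_{\alpha,\gamma}\odot u)\big)&=-\Delta\omega+U_{\alpha,\gamma}\cdot\nabla\omega\\
&=\big(1-(\zeta-1)^2+\gamma(\zeta-1)+i\alpha\big)\frac\omega{r^2}=0
\end{align*}
by \eqref{zeta}. On $\R^2$ the left-hand side is thus a distribution supported at the origin. It is homogeneous of the non-integer degree $\zeta-3$, so it vanishes. It follows that $u-Ku$ is solenoidal and has harmonic curl. Being in $Y$, it is a polynomial, hence a constant $c$. So $u=\Phi(0,c)$ with $c\neq0$. Since $D_su=e^{s\zeta}u$, we get $Zc=\zeta c$. By (\textit{ii}), $Z$ is a real linear combination of $I$ and $J$, so its other eigenvalue is $\bar\zeta$. \hfill\qed

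\section{Proof of Proposition \ref{prop3}}

Let $E_\lambda$ be the kernel of $(\lambda-\Delta)^{-1}\PP$. Away from $\xi=0$, the Fourier transform of $E_\lambda-E$ is
$$
\mathsf m_\lambda(\xi):=-\frac{\lambda}{|\xi|^2(\lambda+|\xi|^2)}\Big(I-\frac{\xi\otimes\xi}{|\xi|^2}\Big).
$$
Hence $\|E_\lambda-E\|_{\dot H^{1+\beta}}\leq C|z|^\beta$. Integrating $\mathsf m_\lambda-\mathsf m_1$, we find $(E_\lambda-E_1)(0)=-\frac{\log z}{4\pi}I$. By symmetry, $(E_1-E)(0)$ is a real multiple of $I$, and we choose $c_*$ to make it zero. Thus
\begin{equation}\label{Eexp}
E_\lambda=E-\frac{\log z}{4\pi}I+h_\lambda,\qquad h_\lambda(0)=0,\qquad\|h_\lambda\|_{\dot H^{1+\beta}}\leq C|z|^\beta.
\end{equation}

We first expand solutions of \eqref{plane} near the origin. Below, $\|\nu\|:=\|\nu\|_{\dot H^{-1-\beta}}$.

\begin{lemma}\label{lem3}
Let $z=e^{-S+i\phi}\in\Sigma$, $S\geq0$. Let $u\in H^{1-\beta}$ solve \eqref{plane} with $g=F\delta_0+\nu+f$, where $\nu\in\dot H^{-1-\beta}$ and $f\in H^{-1+\beta}$. Put $M:=|F|+N+|z|^\beta\|\nu\|$. Then
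\begin{equation}\label{l3a}
|z|^\beta\|u\|_{1-\beta,z}\leq CM,
\end{equation}
\begin{equation}\label{l3b}
u=EF+\cS\nu+Ku+c+h,\qquad h(0)=0,\quad\|h\|_{\dot H^{1+\beta}}\leq C|z|^\beta M,
\end{equation}
and the constant vector $c$ satisfies
\begin{equation}\label{l3c}
e^{SZ}(-4\pi c+r)+\Gamma_SBF-i\phi F=-4\pi a+r',
\end{equation}
where $|r|\leq C\eps(\|\nu\|+|z|^\beta M)$ and $|r'|\leq C(\eps M+|z|^\beta\|\nu\|)$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We have $\|g\|_{-1-\beta,z}\leq C|z|^{-\beta}M$, so \eqref{l3a} follows from Proposition \ref{prop1}. Put $g_1:=\nu-\dv(U_\infty\odot u)$. By \eqref{hardy} and \eqref{l3a},
$$
|z|^\beta\|g_1\|\leq|z|^\beta\|\nu\|+C\eps M.
$$
We write
$$
u=E_\lambda F+u_f+\cS g_1+h_1,\qquad\hat h_1:=\mathsf m_\lambda\hat g_1.
$$
Here $\|u_f\|_{\dot H^{1+\beta}}\leq C|z|^\beta N$. From the form of $\mathsf m_\lambda$ and the Cauchy--Schwarz inequality,
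$$
\|h_1\|_{\dot H^{1+\beta}}\leq C|z|^{2\beta}\|g_1\|,\qquad|h_1(0)|\leq C|z|^\beta\|g_1\|.
$$
By \eqref{ell}, $\cS g_1=\cS\nu+Ku+\ell^-(u)$. Together with \eqref{Eexp}, this gives \eqref{l3b} with
$$
c=-\frac{\log z}{4\pi}F+a+h_1(0)+\ell^-(u).
$$
In particular,
\begin{equation}\label{unit}
c=-\frac{i\phi}{4\pi}F+a+O(\eps M+\|\nu\|)\quad\text{if }|z|=1.
\end{equation}
The pair $(c,h)$ in \eqref{l3b} is unique, because $h\in X_{1+\beta}$ and $X_{1+\beta}$ contains no nonzero constant.

\medskip

\textit{Step 2.} We sum the two Neumann series
$$
u^-:=(1-K^-)^{-1}\cS\nu\in X_{1-\beta},\qquad u^+:=(1-K^+)^{-1}h\in X_{1+\beta}.
$$
By \eqref{l3b} and \eqref{ell},
$$
u-u^--u^+=\Phi(F,c^*),\qquad c^*:=c-\ell^-(u^-)+\ell^+(u^+).
$$
By \eqref{hardy} and \eqref{hardy2},
\begin{equation}\label{cstar}
|c^*-c|\leq C\eps(\|\nu\|+|z|^\beta M).
\end{equation}

\medskip

\textit{Step 3.} The function $\tilde u:=D_Su$ solves \eqref{plane} with $\tilde z=e^{i\phi}$, the same $F$, and with $\tilde\nu=e^{2S}D_S\nu$, $\tilde f=e^{2S}D_Sf$. This change preserves $a$, $N$ and $M$, while $\|\tilde\nu\|=|z|^\beta\|\nu\|$. We have $\cS\tilde\nu=D_S\cS\nu$. By the uniqueness in Step 1, $\tilde h=D_Sh$. Hence $\tilde u^\pm=D_Su^\pm$, and so $\Phi(F,\tilde c^*)=D_S\Phi(F,c^*)$. By \eqref{dil},
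$$
\tilde c^*=e^{SZ}c^*-\frac1{4\pi}\Gamma_SBF.
$$
On the other hand, \eqref{unit} and \eqref{cstar}, applied to $\tilde u$, give
$$
\tilde c^*=-\frac{i\phi}{4\pi}F+a+O(\eps M+|z|^\beta\|\nu\|).
$$
Equating the two expressions and using \eqref{cstar} once more, we obtain \eqref{l3c}.
\end{proof}

Now let $v$ solve \eqref{res}. Apply fact (c) of Section 3 to
$$
\Xi:=\lambda v-\Delta v+\dv(U\odot v)-f.
$$
We get $\mu\in\mathcal D$ with $\PP\mu=\PP\Xi$, and $\mu(1)=F$ by \eqref{force}. Put $W:=U-U_\infty$ on $\Omega$. By \eqref{H},
\begin{equation}\label{W}
\|W\odot v\|_2+\|W\odot v\|_{X_{-\beta}}\leq C\eps\|v\|_Y.
\end{equation}
Since $\mu-F\delta_0$ has compact support and zero mass, it lies in $\dot H^{-1-\beta}$. So $v$ satisfies the assumptions of Lemma \ref{lem3} with
$$
\nu:=\PP\big(\mu-F\delta_0-\dv(W\odot v)\big).
$$
Identity \eqref{l3b} becomes
\begin{equation}\label{vb}
v=E*\mu+c+b,\qquad b:=Kv-\cS\dv(W\odot v)+h.
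\end{equation}
The field $b$ is solenoidal, because $v$ and $E*\mu$ are. We claim that
\begin{equation}\label{bstar}
\|b\|_*:=\|b\|_Y+\|b\|_{H^1(B_R)}\leq C\eps\|v\|_Y+C|z|^\beta M.
\end{equation}
For $h$, use \eqref{hardy2}. For the term with $W$, use \eqref{W}, \eqref{hardy} and the boundedness of $\nabla\cS\dv$ on $L^2$. For $Kv$, only the gradient on $B_R$ remains to be estimated. Since $v$ vanishes near the origin, $\|U_\infty\odot v\|_{L^2(B_{2R})}\leq C\eps\|v\|_Y$, and this controls the contribution of $v\mathbf 1_{B_{2R}}$. For $|x|\leq R$, $|y|\geq2R$ we have $|\nabla_xk(x,y)|\leq C\eps|y|^{-3}$, and this controls the rest. So \eqref{bstar} holds.

Since $v=0$ on $\OO$, Lemma \ref{lem2} applies to \eqref{vb}. It gives
$$
|4\pi c+\Lambda F|\leq C\|b\|_*,\qquad\|v\|_Y+\|\nu\|\leq C(|F|+\|b\|_*)+C\eps\|v\|_Y.
$$
Insert \eqref{bstar} into the second inequality. As $\eps$ and $|z|^\beta\leq\eps^{\beta/2}$ are small, the terms with $\|v\|_Y$ and $\|\nu\|$ on the right can be absorbed. We obtain
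$$
\|v\|_Y+\|\nu\|+M\leq C(|F|+N),\qquad|4\pi c+\Lambda F|\leq C\eps^{\beta/2}(|F|+N).
$$
Now \eqref{l3a} gives \eqref{apriori}. In \eqref{l3c} replace $-4\pi c$ by $\Lambda BF$, and $i\phi F$ by $i\phi BF$. Since $B=I+O(\eps)$, the errors are admissible, and \eqref{match} follows. \hfill\qed

\section{Proof of Proposition \ref{prop4}}

The operator $-L$ is a lower order perturbation of the Stokes operator, so it generates an analytic semigroup on $\mathcal H$ and on $V'$. The map $v\mapsto U\odot v$ is compact from $V$ to $L^2$, since $U$ vanishes at infinity. Hence, for $\lambda\notin(-\infty,0]$, the operator $\lambda+L:V\to V'$ is Fredholm of index zero.

Let $z\in\Sigma$, $|z|\geq\sqrt\eps$. Test \eqref{res} with $\bar v$. The term with $U$ is bounded by $C\eps\|v\|_2\|\nabla v\|_2\leq C\sqrt\eps\|v\|_{1,z}^2$. So $\|v\|_{1,z}\leq C\|f\|_{-1,z}$, which implies
\begin{equation}\label{resest}
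|z|^\beta\|v\|_{1-\beta,z}\leq CN.
\end{equation}
In particular, $\lambda+L$ is invertible for these $z$. By the analytic Fredholm theorem, the spectrum of $-L$ outside $(-\infty,0]$ consists of isolated eigenvalues.

Solutions of \eqref{ns} satisfy
\begin{equation}\label{duhamel}
v(t)=e^{-tL}v_0-\int_0^te^{-(t-s)L}\dv(v\otimes v)(s)\,ds.
\end{equation}

(\textit{i}) Here the constants also depend on $\eta$ and $C_1$. By the hypothesis and \eqref{apriori}, estimate \eqref{resest} holds whenever $|\arg\lambda|\leq\frac\pi2+2\eta$. So this sector contains no spectrum, and for $0\leq\theta\leq1-\beta$
$$
\|(\lambda+L)^{-1}f\|_{\dot H^\theta}\leq C|z|^{\theta-1}N,\qquad N\leq C\min\big(|z|^{-1}\|f\|_2,\ |z|^{-\beta}\|f\|_{\dot H^{-1+\beta}}\big).
$$
Integrate $e^{t\lambda}(\lambda+L)^{-1}$ along the rays $|\arg\lambda|=\frac\pi2+2\eta$, joined by an arc of radius $1/t$. This gives
\begin{equation}\label{semi}
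\|e^{-tL}f\|_{\dot H^\theta}\leq C\min\big(t^{-\frac\theta2}\|f\|_2,\ t^{-\frac{1+\theta-\beta}2}\|f\|_{\dot H^{-1+\beta}}\big).
\end{equation}
Since $C_c^\infty\subset\dot H^{-1+\beta}$, it follows by density that $t^{\theta/2}\|e^{-tL}v_0\|_{\dot H^\theta}\to0$ as $t\to\infty$, for every $v_0\in\mathcal H$.

We conclude by Kato's argument \cite{Ka}. Put $\sigma:=\frac{1+\beta}2\leq1-\beta$. By the product law in the plane (see \cite[Ch.\,2]{BCD}),
$$
\|\dv(v\otimes v)\|_{\dot H^{-1+\beta}}\leq C\|v\otimes v\|_{\dot H^\beta}\leq C\|v\|_{\dot H^\sigma}^2.
$$
Put $y_\theta(t):=t^{\theta/2}\|v(t)\|_{\dot H^\theta}$. By \eqref{duhamel} and \eqref{semi}, for $\theta\in\{0,\sigma\}$,
\begin{equation}\label{kato}
y_\theta(t)\leq t^{\frac\theta2}\|e^{-tL}v_0\|_{\dot H^\theta}+C\int_0^1(1-\tau)^{-\frac{1+\theta-\beta}2}\tau^{-\sigma}y_\sigma(t\tau)^2\,d\tau.
\end{equation}
The weight in this integral is integrable.

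If $v_0\in V$, then $y_\sigma$ is continuous and $y_\sigma(0)=0$. So, when $\|v_0\|_2$ is small, \eqref{kato} yields $y_0+y_\sigma\leq C\|v_0\|_2$ for all $t$. This bound extends to small $v_0\in\mathcal H$ by continuous dependence and weak lower semicontinuity of the norms. Let $l:=\limsup_{t\to\infty}y_\sigma(t)$. By \eqref{kato} and Fatou's lemma, $l\leq Cl^2$. Since $l$ is small, $l=0$. Then \eqref{kato} gives $y_0(t)\to0$. The claims on the $L^4$ norm follow by interpolation and the embedding $\dot H^{1/2}\subset L^4$.

\medskip

(\textit{ii}) The argument is standard, cf.\,\cite{Yu}, and the constants in it depend on $U$. The eigenvalues with $\re\lambda>0$ satisfy $|\lambda|\leq\eps$ and can accumulate only at $0$. So one of them, say $\lambda_0$, has the largest real part $\omega>0$. Let $\psi$ be an eigenfunction, chosen real if $\lambda_0$ is real. Then $w(t):=\re(e^{\lambda_0t}\psi)$ satisfies
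$$
\|w(t)\|_2\geq c_0e^{\omega t},\qquad\|w(t)\|_4\leq C_2e^{\omega t}
$$
for some $c_0,C_2>0$. By analyticity of the semigroup and Ladyzhenskaya's inequality,
$$
\|e^{-tL}\|_{V'\to L^2\cap L^4}\leq C(1+t^{-3/4})e^{3\omega t/2}.
$$
Take $v_0=\tau w(0)$ with $\tau>0$ small, and note that $\|\dv(v\otimes v)\|_{V'}\leq C\|v\|_4^2$. As long as $\|v(t)\|_4\leq2C_2\tau e^{\omega t}$, formula \eqref{duhamel} gives
$$
\|v(t)-\tau w(t)\|_{L^2\cap L^4}\leq C\tau^2e^{2\omega t}.
$$
By continuity, this persists until $\tau e^{\omega t}$ reaches a small number $\tau_0$ that does not depend on $\tau$. At that time $\|v(t)\|_2\geq c_0\tau_0/2$. \hfill\qed

\section{Proof of Theorem \ref{thm1}}

Throughout this section $z=e^{-S+i\phi}\in\Sigma$ and $|z|\leq\sqrt\eps$. In particular, $S\geq\frac12\log\frac1\eps$ is large.

\medskip

\textit{Step 1: the non-resonant case.} This step is valid for every profile. We claim that there is $K_0=K_0(\Omega,\beta)$ such that
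\begin{equation}\label{nonres}
\|\Gamma_S^{-1}\|\leq K_0^{-1}\quad\Longrightarrow\quad|F|\leq N.
\end{equation}
Indeed, $e^{SZ}=I+Z\Gamma_S$, so $\Gamma_S^{-1}e^{SZ}=\Gamma_S^{-1}+Z$. Hence \eqref{match} gives
$$
BF=\Gamma_S^{-1}(i\phi BF-4\pi a+r_2)+(\Gamma_S^{-1}+Z)(r_1-\Lambda BF).
$$
Thus $|F|\leq C(K_0^{-1}+\eps)(|F|+N)$, and \eqref{nonres} follows for $K_0$ large and $\eps$ small.

\medskip

\textit{Step 2: the exponent $\zeta$.} Let $U_\infty=U_{\alpha,\gamma}$. Write $Z=\zeta_1I+\zeta_2J$ and $\zeta=\zeta_1+i\zeta_2$. By Proposition \ref{prop2}, $\zeta$ solves \eqref{zeta}, possibly with $\alpha$ replaced by $-\alpha$. Taking imaginary and real parts, we get
\begin{equation}\label{reim}
|\alpha|=|\zeta_2|(2+\gamma-2\zeta_1),\qquad\gamma=\zeta_2^2+\zeta_1(2+\gamma-\zeta_1).
\end{equation}
For $\zeta\neq0$ put
$$
S_1:=\frac{2\pi|\zeta_2|}{|\zeta|^2},\qquad\vartheta:=\frac{2\pi\zeta_1}{|\zeta|^2},\qquad\text{so that}\quad\frac{2\pi i}\zeta={\rm sgn}(\zeta_2)S_1+i\vartheta.
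$$
Suppose that $\zeta\neq0$, and that either $|\vartheta|\leq2K_0$ or $|\gamma|\leq\alpha^2$. In both cases \eqref{reim} shows that $\alpha\neq0$ and $|\gamma|+|\zeta_1|\leq C\alpha^2$. Using \eqref{reim} again, we find $\zeta_2^2=\alpha^2/4+O(\alpha^4)$ and $2\zeta_1=\gamma-\alpha^2/4+O(\alpha^4)$. Therefore
\begin{equation}\label{theta}
\vartheta=\pi\Big(\frac{4\gamma}{\alpha^2}-1\Big)+O(\alpha^2),\qquad S_1=\frac{4\pi}{|\alpha|}+O(|\alpha|).
\end{equation}

\medskip

\textit{Step 3: the resonant case.} Suppose that $\zeta\neq0$ and
\begin{equation}\label{reson}
|S-2\pi ik/\zeta|\leq K_1
\end{equation}
for an integer $k$ and a constant $K_1=K_1(\Omega,\beta)$. Since $S$ is large, $k\zeta_2>0$. We have $e^{S\zeta}=1+O(\eps)$ and
$$
\frac{e^{S\zeta}-1}\zeta=S-|k|S_1-ik\vartheta+O(\eps).
$$
Hence \eqref{match} turns into
\begin{equation}\label{model}
\mathcal M_k(t)F=-4\pi a+O\big(\eps^{\beta/2}(|F|+N)\big),
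\end{equation}
where
$$
\mathcal M_k(t):=tI+\Lambda-k\vartheta J,\qquad t:=-\log z-|k|S_1.
$$
By \eqref{reson}, the entries of $\mathcal M_k(t)$ are bounded by $C$. Moreover, $\im t=-\arg z$ and
\begin{equation}\label{det}
\det\mathcal M_k(t)=(t+\Lambda_0)^2+k^2\vartheta^2-\kappa^2.
\end{equation}

\medskip

\textit{Step 4: proof of {\rm(\textit{i})}.} We verify the hypothesis of Proposition \ref{prop4}(\textit{i}). Let $|\arg z|\leq\frac\pi4+\eta$. If $\zeta=0$, then $\Gamma_S=SI$. If $|e^{S\zeta}-1|>K_0|\zeta|$, then $\|\Gamma_S^{-1}\|=|\zeta|/|e^{S\zeta}-1|<K_0^{-1}$. In both cases \eqref{nonres} applies.

In the remaining case, $\zeta\neq0$ and \eqref{reson} holds for some $k$ with $K_1=2K_0$. Then $k\neq0$ and $|\vartheta|\leq|k\vartheta|\leq2K_0$. By \eqref{theta} and the hypothesis, $|\vartheta|\geq\pi(\Theta+\frac\eta2)$ for small $\eps$. Since $\Theta\geq\frac14$,
$$
k^2\vartheta^2-\kappa^2\geq\pi^2\Big(\frac1{16}+\Theta\eta+\frac{\eta^2}4\Big)\geq\Big(\frac\pi4+\frac{\pi\eta}2\Big)^2.
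$$
So both roots of \eqref{det} are at distance at least $\eta/2$ from the strip $|\im t|\leq\frac\pi4+\eta$. It follows that $\|\mathcal M_k(t)^{-1}\|\leq C\eta^{-2}$. For $\eps$ small in terms of $\eta$, \eqref{model} now yields $|F|\leq C\eta^{-2}N$, as required.

\medskip

\textit{Step 5: proof of {\rm(\textit{ii})}.} Here $|\gamma|\leq\alpha^2$, so \eqref{theta} gives $|\vartheta|\leq\pi(\Theta-\frac\eta2)$ for small $\eps$. Take $k={\rm sgn}\,\zeta_2$. Since $\eta\leq\frac14\leq\Theta$,
$$
\vartheta^2-\kappa^2\leq\pi^2\Big(\frac1{16}-\Theta\eta+\frac{\eta^2}4\Big)\leq\frac{\pi^2}{16}(1-3\eta)\leq\Big(\frac\pi4-\eta\Big)^2.
$$
So both roots of \eqref{det} lie in the rectangle
$$
\Pi:=\Big\{t:\ |\re t+\Lambda_0|\leq\kappa+1,\quad|\im t|\leq\frac\pi4-\frac\eta2\Big\},
$$
at distance at least $\eta/2$ from $\partial\Pi$. For $t\in\Pi$ put $z=e^{-t-S_1}$. Then $|z|\leq\sqrt\eps$ and \eqref{reson} holds. Also, $\re\lambda>0$, and $|\lambda|$ is comparable to $e^{-8\pi/|\alpha|}$ by \eqref{theta}. In view of Proposition \ref{prop4}(\textit{ii}), it suffices to show that one of these $\lambda$ is an eigenvalue of $-L$.

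Suppose that none is. Let $t_0$ be a root of \eqref{det}, and let $z_0$ be the corresponding value of $z$. Choose a unit vector $e\in\C^2$ with $e^{\sf T}\mathcal M_k(t_0)=0$. Define $f$ by
$$
\hat f(\xi):=|z_0|^{-2}(z_0^2+|\xi|^2)\mathbf 1_{|\xi|\leq|z_0|}\,\bar e.
$$
Then $N\leq C$ for all $t\in\Pi$, and $a=\bar e/(8\pi)$ at $t=t_0$.

The solution of \eqref{res} is holomorphic in $t$ near $\Pi$. By \eqref{force}, so is $F=F(t)$. On $\partial\Pi$ we have $\|\mathcal M_k(t)^{-1}\|\leq C\eta^{-2}$, so \eqref{model} gives $|F|\leq C\eta^{-2}$ there. By the maximum principle, $|F(t_0)|\leq C\eta^{-2}$. Multiplying \eqref{model} at $t=t_0$ by $e^{\sf T}$, we arrive at
$$
\tfrac12=4\pi|e^{\sf T}a|\leq C\eta^{-2}\eps^{\beta/2}.
$$
This is false for small $\eps$. \hfill\qed

\section{Proof of Theorem \ref{thm2}}

By \eqref{nonres} and Proposition \ref{prop4}(\textit{i}), it suffices to show that $\|\Gamma_S^{-1}\|\leq K_0^{-1}$ for all $S\geq\frac12\log\frac1\eps$. Put $\chi(x):=x/(e^x-1)$, and let $x_1,x_2$ be the eigenvalues of $SZ$. If they are not poles of $\chi$, then
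\begin{equation}\label{newton}
S\,\Gamma_S^{-1}=\chi(SZ)=\chi(x_1)I+\frac{\chi(x_1)-\chi(x_2)}{x_1-x_2}(SZ-x_1I),
\end{equation}
where the quotient means $\chi'(x_1)$ if $x_1=x_2$. On the set
$$
\mathcal G:=\{x:\ |\im x|\leq\max(\pi,|\re x|)\}
$$
we have $|\chi(x)|\leq C(1+|x|)$ and $|\chi'(x)|\leq C$.

Suppose first that $x_1,x_2\in\mathcal G$. They are real or complex conjugate, so the segment between them lies in $\mathcal G$. Then \eqref{newton} gives $\|\Gamma_S^{-1}\|\leq C(S^{-1}+\eps)$, which is small. If a reflection is a symmetry of $U_\infty$, we are always in this case. Indeed, $Z$ then commutes with the reflection by Proposition \ref{prop2}(\textit{ii}), and so has real eigenvalues.

Otherwise $|\gamma|\geq A\eps^2$, and $Z$ has eigenvalues $\zeta_1\pm i\zeta_2$ with $|\zeta_2|>|\zeta_1|$ and $S|\zeta_2|>\pi$. For large $A$, Proposition \ref{prop2}(\textit{i}) gives $|\zeta_1|=\frac12|\tr Z|\geq A\eps^2/4$. For $j=1,2$,
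$$
|e^{x_j}-1|\geq|e^{S\zeta_1}-1|\geq\tfrac12\min(1,S|\zeta_1|)\geq\frac{|\zeta_1|}{2|\zeta_2|}.
$$
Hence $|\chi(x_j)|\leq4S\zeta_2^2/|\zeta_1|$, and \eqref{newton} yields
$$
\|\Gamma_S^{-1}\|\leq\frac{4\zeta_2^2}{|\zeta_1|}\Big(1+\frac{2\|Z\|}{|\zeta_2|}\Big)\leq\frac{12\|Z\|^2}{|\zeta_1|}\leq\frac CA.
$$
It remains to choose $A$ large. \hfill\qed

\end{document}
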